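\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\bZ{\mathbb Z}
\def\bR{\mathbb R}
\def\Pv{\mathbf P}
\def\Ev{\mathbf E}
\def\cL{\mathcal L}
\def\cD{\mathcal D}
\def\cV{\mathcal V}
\def\fh{\mathfrak h}
\def\ind{\mathbf 1}
\def\e{\varepsilon}
\def\bo{\mathbf o}
\def\by{\mathbf y}
\def\bz{\mathbf z}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[KPZ universality near ASEP]{KPZ universality in a neighborhood of the asymmetric simple exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{exclusion process, particle current, second class particle, coupling, KPZ fixed point, directed landscape, renormalization}
\subjclass[2020]{60K35}

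\begin{abstract}
We prove that every finite range exclusion process whose rates are close enough to those of an asymmetric simple exclusion process converges to the KPZ fixed point. The perturbation is fixed and may depend on the local configuration in any way. Neither attractiveness nor any knowledge of invariant distributions is assumed. In particular the current has Tracy--Widom fluctuations, and the discrepancies caused by one extra particle spread on the scale $t^{2/3}$.
\end{abstract}
\maketitle

\section{Introduction}

In the $(p,q)$ asymmetric simple exclusion process (ASEP), particles on $\bZ$ step right at rate $p$ and left at rate $q$, provided the target site is vacant. Throughout, $0\le q<p$ and $p+q=1$. Bal\'azs and Sepp\"al\"ainen \cite{BS,BS2} proved that the second class particle fluctuates on the scale $t^{2/3}$, and that the current across a characteristic has variance of that order. These exponents, and the limit laws that go with them, are expected to be insensitive to the jump rules. Their proof needs product invariant distributions and an order preserving coupling. Other proofs need exact formulas. An arbitrarily small change in the rates generally destroys all three.

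In this paper we show that the exponents and the limit laws survive every sufficiently small local change of the rates. The proof has two parts.

\medskip

(i) The KPZ fixed point is stable. If a growth model with a local variational formula is close to it at many consecutive scales, then it is closer still at the next scale, once four constants are adjusted. This is proved in Sections \ref{sc:pert} and \ref{sc:lin}.

\medskip

(ii) The perturbed process has no variational formula and is not monotone. We show that it has both properties up to a small error, and that discrepancies travel only along near geodesics. For ASEP this is a form of the microscopic concavity of \cite{BS}. It is then carried from scale to scale together with (i).

\medskip

{\bf Definition and graphical construction.}
Fix a range $r_0$. For $1\le|k|\le r_0$ let $c_k\ge0$ be a function of the coordinates $(\omega_j:|j|\le r_0)$ of $\omega\in\{0,1\}^\bZ$. A particle at $i$ jumps to a vacant site $i+k$ at rate $c_k(\omega_{i+\cdot})$. The process is an {\sl $\e$-perturbation} of $(p,q)$-ASEP, $\e\le1$, if
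\[
|c_1-p|\le\e,\qquad |c_{-1}-q|\le\e,\qquad c_k\le\e\ \text{ for }|k|\ge2 .
\]
Attach to each pair $(i,k)$ a Poisson clock of rate 2 whose rings carry independent uniform marks $U\in[0,1]$. At a ring the jump $i\to i+k$ is made if the exclusion rule allows it and $2U\le c_k(\omega_{i+\cdot})$.

\medskip

{\bf Basic coupling and discrepancies.}
Processes that use the same clocks and marks are in {\sl basic coupling}. A {\sl discrepancy} is a site where two of them differ. In ASEP a single discrepancy stays single and is the second class particle. In a perturbation it can produce new discrepancies of both signs.

\medskip

{\bf Current and height.}
Let $J_0(t)$ be the net number of particles that cross the edge $(0,1)$ to the right by time $t$, and define $J_z(t)$ by $J_{z-1}(t)-J_z(t)=\omega_z(t)$. The height function $h_t(z)=-2J_z(t)-z$ has increments $\pm1$. We interpolate linearly between sites. Given constants $\pi=(H,V,\alpha,\beta)$, a density $\rho$ and a scale $T$, the rescaled height is
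\be\label{eq:scale}
\fh^T_t(x)=\frac{HTt-\rho z-J_z(Tt)}{\beta T^{1/3}},\qquad z=VTt+\alpha T^{2/3}x .
\ee

\medskip

{\bf The limit.}
$\cL(x,s;y,t)$ denotes the directed landscape \cite{DOV}. The KPZ fixed point \cite{MQR} started from $f$ is the process $\sup_x\{f(x)+\cL(x,0;y,t)\}$. Upper semicontinuous functions are given the topology of local convergence of hypographs.

\begin{theorem}\label{th:main}
For each $p>q\ge0$, range $r_0$ and density $\rho\in(0,1)$ there is $\e>0$ with the following property. Every $\e$-perturbation of $(p,q)$-ASEP has constants $H,V\in\bR$ and $\alpha,\beta>0$ such that, as $T\to\infty$,
\[
\fh^T_t(y)\ \Longrightarrow\ \sup_x\,\{f(x)+\cL(x,0;y,t)\}
\]
uniformly on compact subsets of $\{t>0,\ y\in\bR\}$. This holds for all initial states, independent of the clocks, such that $\fh_0^T\Rightarrow f\not\equiv-\infty$ and $\sup_x\fh^T_0(x)/(1+|x|)$ is tight. For finitely many jointly convergent initial states in basic coupling the convergence is joint, with one and the same $\cL$.
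\end{theorem}

The next theorem gives the counterparts of the results of \cite{BS} and \cite{TW}.

\begin{theorem}\label{th:cor}
Consider a process as in Theorem \ref{th:main}.

{\rm(a)} If initially the sites $i\le0$ are occupied and the others vacant, then $(Ht-\rho Vt-J_{Vt}(t))/(\beta t^{1/3})$ converges to the GUE Tracy--Widom law.

{\rm(b)} If the initial occupations are i.i.d.\ Bernoulli$(\rho)$, then $t^{-2/3}\Var J_{Vt}(t)$ converges to a limit in $(0,\infty)$.

{\rm(c)} Couple two processes that start with a discrepancy at the origin and common i.i.d.\ Bernoulli$(\rho)$ occupations elsewhere. Let $\Delta(t)$ be the largest distance from $Vt$ to a discrepancy at time $t$. For every $m\ge1$ there is $C$ such that for large $t$
\[
C^{-1}t^{2m/3}\le\Ev\,\Delta(t)^m\le Ct^{2m/3}.
\]
\end{theorem}

The number $\e$ comes from a compactness argument and is not explicit. The four constants are obtained as limits. The Bernoulli distribution in (b) and (c) is in general not invariant, and no invariant distribution of the perturbed process appears in the proof.

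For ASEP itself, Theorem \ref{th:main} is due to Matetski, Quastel and Remenik \cite{MQR} when $q=0$, and in the joint form to Aggarwal, Corwin and Hegde \cite{ACH1,ACH2}. We use these results. Earlier work on nonsolvable particle systems relies on explicit invariant distributions or on a vanishing perturbation. The exponents are known for attractive models with product invariant distributions and microscopic concavity \cite{BKS}. For configuration dependent rates that preserve Bernoulli distributions, Quastel and Valk\'o \cite{QV} bound the diffusivity between $t^{1/4}$ and $t^{1/2}$ in the Laplace sense, against the predicted $t^{1/3}$. Quastel and Sarkar \cite{QS} compare the totally asymmetric process with exclusion processes that have configuration independent rates; see \cite{DZ} for the regime this covers. General speed changes are treated in \cite{Y} under weak asymmetry.

Our exchange of thin time slices, and its localization to the set of near contact, follow Dauvergne and Zhang \cite{DZ}. Compactness followed by a Liouville theorem is a scheme familiar from homogenization \cite{AL}. Lemma \ref{lm:label} combines the idea of \cite{BS}, a dynamics on the labels of second class particles, with G\"artner's transform \cite{Ga}. Related approximate variational formulas for ASEP appear in \cite{ACH2}.

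\medskip

{\bf Organization of the paper.}
Section \ref{sc:DL} collects facts about $\cL$. Sections \ref{sc:pert} and \ref{sc:lin} prove the stability result and do not involve particles. Section \ref{sc:hyp} states four hypotheses about the particle system at a given scale. Section \ref{sc:step} propagates them, and Section \ref{sc:base} verifies them at the initial scales. Section \ref{sc:end} deduces the theorems.

\medskip

{\bf Further notation.}
For functions and kernels, $\star$ is composition with $(\sup,+)$ in place of $(\sum,\times)$. Thus $(f\star S)(y)=\sup_x\{f(x)+S(x,y)\}$ and $f\star g=\sup(f+g)$. Put $\cL_{s,t}=\cL(\cdot,s;\cdot,t)$ and
\[
P_t(f,g)=\Pv\{f\star\cL_{0,t}\star g\le0\}.
\]
In {\sl $t$-units}, time, space and height are measured in multiples of $t$, $t^{2/3}$ and $t^{1/3}$. {\sl Dyadic} means a power of 2. Random variables are {\sl light} if their upper tails are uniformly bounded by $C\exp(-u^a)$ for some $a>0$. A quantity is {\sl negligible} in $s$ if it is $O(s^\ell)$ for every $\ell$. Constants $C$ and $a'$ change from line to line. Exponents called $A,A_0,A_1,B$ are absolute.

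\section{Estimates for the directed landscape}\label{sc:DL}

We use the following facts.

\smallskip

(F1) \cite{DOV} $\cL$ is the scaling limit of Brownian last passage percolation. It has independent increments, and $\cL_{r,t}=\cL_{r,s}\star\cL_{s,t}$. Its law is invariant under translations, time reversal, passage to $t$-units, and the shears
\be\label{eq:shear}
\cL\mapsto\cL(x+\sigma s,s;y+\sigma t,t)+2\sigma(y-x)+\sigma^2(t-s).
\ee
$\cL(0,0;0,1)$ has the GUE Tracy--Widom law. Up to logarithmic factors and a light constant, $\cL+(x-y)^2/(t-s)$ is bounded by $(t-s)^{1/3}$, and is locally H\"older $1/2$ in space and $1/3$ in time. In the same sense a geodesic stays within $(t-s)^{2/3}$ of its chord.

\smallskip

(F2) Let $m$ intervals $I_i$ be at mutual distances at least $D$. The restrictions of $\cL_{0,1}$ to the squares $I_i^2$ can be coupled with independent copies, with failure probability at most $Cme^{-D}$. To see this in the prelimit, keep the noise in a strip around $I_i$ and resample it elsewhere. Nothing changes on $I_i^2$ unless a geodesic between extreme points of $I_i$ leaves the strip.

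\smallskip

(F3) Almost surely geodesics have these properties.

(a) Geodesics from time 0 to time 1 with endpoints in a compact set form a compact family. They have finitely many restrictions to $[\tau,1-\tau]$, $\tau>0$. Each restriction is the unique geodesic between its endpoints, and lies on a geodesic between rational points \cite{DSV,Bh2}.

(b) The number of their positions at a fixed interior time has all moments \cite[Lemma 3.12]{GZ}. That lemma counts unique geodesics, which is enough by (a).

(c) Fix $t$. If $(z,t)$ is an interior point of a geodesic, then any two geodesics that end at $(z,t)$ share a final segment. Indeed, along a fixed geodesic the exceptional times have dimension $1/3$ \cite{Bh1}. Now use (a), Fubini's theorem and stationarity in time.

(d) There is an absolute $C_0$ such that, for every geodesic and all large dyadic $M$, its mean absolute displacement over the intervals of the time grid $M^{-1}\bZ$ is at most $C_0$ in $M^{-1}$-units. Indeed, $\Ev\exp\sup\cL_{0,1}\le Ce^{-d^2/2}$ over two unit cells at distance $d$. So the probability that some sequence of $l$ cells with a given start has weight at least $-l$ and mean displacement above $C_0$ is at most $e^{-l}$. Apply the Borel--Cantelli lemma.

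\smallskip

(F4) \cite{CHH} On a compact interval the increments of $\cL_{0,1}(0,\cdot)$ have a density with all moments, relative to Brownian motion. Brownian motions have variance 2 per unit length.

\smallskip

For $R\ge2$ let $\cD(R)$ be the compact set of upper semicontinuous $f:\bR\to[-\infty,\infty)$ with
\[
f(x)\le R-|x|/R\quad\text{for all }x,\qquad \sup f\ge-R .
\]
The least such $R$ is the {\sl size} of $f$.

\begin{lemma}\label{lm:dens}
There is $A_0$ such that for $f,g\in\cD(R)$, $Z=f\star\cL_{0,1}\star g$ and $\delta\le1$ we have $\Pv\{|Z|\le\delta\}\le CR^{A_0}\delta$. If $u\ge1$ and $R^{A_0}\delta u\le1$, then also
\be\label{eq:hazard}
\Pv\{|Z|\le\delta\}\le CR^{A_0}\delta u\,\Pv\{Z>\delta\}+e^{-u^2/2}.
\ee
\end{lemma}

\begin{proof}
Brownian last passage values are convex increasing functions of Gaussian increments. Hence $\cL_{0,1}$ is positively associated. By Ehrhard's inequality \cite{Eh}, $\psi(r)=\Phi^{-1}(\Pv\{Z\le r\})$ is concave, where $\Phi$ is the normal distribution function. Evaluating at maximizers of $f$ and $g$ gives $\psi(r_1)\le0$ for $r_1=-CR^4$. So $\psi'\le-\psi(r_1-1)$ on $[-1,1]$.

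Cover $\{|x|,|y|\le CR^6\}$ by squares of side $C^{-1}R^{-A_1}$, with $A_1$ large. The Tracy--Widom lower tail and the modulus of continuity show that $\cL_{0,1}\le r_1-1-2R$ on a given square with probability at least $\exp(-CR^{12})$. Pairs $(x,y)$ outside the box contribute at most $r_1-1$ to $Z$ with probability at least $1/2$. By association, $-\log\Pv\{Z\le r_1-1\}$ is bounded by a power of $R$. Thus $\psi'\le CR^{A_0}$ on $[-1,1]$. The first claim follows. For the second, distinguish whether $\psi(-\delta)\ge u$, and use $\Phi'(v)\le C(1+v_+)(1-\Phi(v))$.
\end{proof}

\begin{lemma}\label{lm:feller}
For $t>0$ and a compact interval $I$, the law of $(f\star\cL_{0,t})|_I$ is continuous in total variation as a function of $f\in\cD(R)$.
\end{lemma}

\begin{proof}
Let $f_n\to f$. By truncation, symmetry and density we may assume that $t=1$, that $I=[1,y_0]$, and that each $f_n$ is supported on finitely many rationals in $[1,x_0]$. Put $F_n=f_n\star\cL_{0,1}$. By \cite[Section 3]{SV},
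\[
F_n(y)=\max_{i\le l}\{G_i^n+\mathcal A[(0,i)\to(y,1)]\},\qquad y\in I,
\]
for all $l$ above a finite random bound that does not depend on $n$. The bracket is a last passage value across the Airy line ensemble $\mathcal A$. The numbers $G^n_i\le G_1^n=F_n(0)$ are measurable with respect to $\mathcal F_-=\sigma(\mathcal A|_{(-\infty,0]})$. At a uniformly small cost in total variation we may fix $l$. Given $\mathcal F_-$, the increments of the top $l$ lines on $[0,y_0]$ are absolutely continuous with respect to Wiener measure \cite{CH}.

The right side is the top path of a system of reflected paths started from $G^n$. Under any such driving law, its law on $I$ is continuous in total variation as a function of $G\in\bR\times[-\infty,\infty)^{l-1}$. Indeed, at $y=1/2$ the positions are distinct and continuous in $G$. On a short interval after $1/2$ no reflection occurs, with high probability. There a small adapted Cameron--Martin shift merges the systems started from two nearby $G$.

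So the conditional laws of $F_n|_I$ are almost surely totally bounded in total variation. They converge weakly, because $F_n\to f\star\cL_{0,1}$ almost surely. Hence they converge in total variation.
\end{proof}

Let $\mu$ be two-sided Wiener measure with Lebesgue distributed $f(0)$. Let $\nu$ be the local limit of $e^{-f(-r)-f(r)-2r}\mu(df)$ as $r\to\infty$. Under $\nu$ the value $f(0)$ has density $e^{-2f(0)}$, and $f$ has drift $-2$ away from the origin. This infinite measure is translation invariant. Put $(F\diamond\cL_{0,t})(x)=\inf_y\{F(y)-\cL_{0,t}(x,y)\}$, so that
\be\label{eq:adj}
F\diamond\cL_{0,t}\ge b\quad\Longleftrightarrow\quad F\ge b\star\cL_{0,t}.
\ee

\begin{lemma}\label{lm:dual}
The distribution of $(f,f\star\cL_{0,t})$ with $f\sim\nu$ equals $C_t$ times that of $(F\diamond\cL_{0,t},F)$ with $F\sim\nu$. The constant $C_t$ is bounded for $t\le1$.
\end{lemma}

\begin{proof}
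With $\mu$ for $\nu$ and $C_t=1$, this is the scaling limit of the time reversal of the stationary totally asymmetric process. Multiply by $e^{-f(-r)-f(r)-2r}$. On the right, write this factor as $e^{-F(-r)-F(r)-2r}e^{\xi_-+\xi_+}$ with $\xi_\pm=(F-f)(\pm r)$. Under the tilted measure the law of $\xi_\pm$ converges as $r\to\infty$, with all exponential moments bounded. By (F1) and (F2), $\xi_-$, $\xi_+$ and the restriction of $(f,F)$ to a fixed interval become independent. Let $r\to\infty$.
\end{proof}

\section{Perturbations of the landscape}\label{sc:pert}

Put $c=1/100$. Let $K$ be a large number, to be chosen after all absolute exponents. A {\sl block model} with dyadic step $t_0$ is a sequence of i.i.d., translation invariant, upper semicontinuous random kernels $S_{(j-1)t_0,jt_0}:\bR^2\to[-\infty,\infty)$. Their compositions are denoted by $S_{s,t}$. Put
\[
k_t(f,g)=\Pv\{f\star S_{0,t}\star g\le0\}-P_t(f,g),\qquad
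\|k\|=\sup_R\ \sup_{f,g\in\cD(R)}R^{-K}|k(f,g)| .
\]
The model has {\sl accuracy} $\eta$ if $t_0\le\eta^{10}$ and the following hold, with fixed constants $C$ and $a$.

\smallskip

(A1) For dyadic $t\in[t_0,1]$, in $t$-units, the variables
\[
\sup\{S_{s,s'}(x,y)+|x-y|:0\le s<s'\le1,\ |y|\le1,\ x\in\bR\},\qquad \sup_{|x|,|y|\le1}-S_{0,1}(x,y)
\]
exceed $u$ with probability at most $C\exp(-u^a)$.

(A2) If intervals $I_i\subset[-R,R]$ are at mutual distances at least $Dt_0^{1/4}$, $D\ge1$, then the restrictions of one block to the $I_i^2$ can be coupled with independent copies, with failure probability at most $CR^2\exp(-(D/t_0)^a)$.

(A3) For dyadic $t\in[t_0,1]$, in $t$-units, $\|k_t\|\le C\eta t^{-c}$.

\smallskip

The landscape satisfies (A1) and (A2). By (A1), composition with $S$ or $\cL$ on either side changes size $R$ to at most $C(R+\Xi)$ with $\Xi$ light. The exchange identity is
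\be\label{eq:tele}
k_{s+t}(f,g)=\Ev k_t(f\star S_{0,s},g)+\Ev k_s(f,\cL_{0,t}\star g).
\ee
The aim of this section is compactness of $k/\eta$ as $\eta\to0$. First we show that $k$ is local, with errors that retain the factor $\eta$.

\begin{lemma}\label{lm:loc}
Let $t\in[\eta,1]$ be dyadic and work in $t$-units. Let $f,g\in\cD(R)$, $1\le D\le R$, and $\mathcal E=C\eta t^{-c}R^C\exp(-D^{a'})$.

{\rm(a)} If $f(x)+g(x)\ge D$ for some $x$, then $|k_t(f,g)|\le\mathcal E$.

{\rm(b)} Let $I_1,\dots,I_m\subset[-R,R]$, $m\ge0$, be closed intervals at mutual distances at least $30D$. Assume the restrictions $f_i,g_i$ to $I_i$ lie in $\cD(R)$. Suppose that $f(x)+g(y)-|x-y|/2$ is at most $-D$ off $\bigcup I_i^2$ and, if $m\ge2$, at most $3D$ everywhere. Then
\be\label{eq:cluster}
\Bigl|k_t(f,g)-\prod_i(P_t+k_t)(f_i,g_i)+\prod_iP_t(f_i,g_i)\Bigr|\le\mathcal E .
\ee
The same holds for durations that are a bounded multiple of $t$.
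\end{lemma}

\begin{proof}
Bisect $[0,1]$ repeatedly, down to single blocks. For an interval $Q=[s,s']$ of this tree let $k_Q=k_{|Q|}(f\star S_{0,s},\cL_{s',1}\star g)$. Passing to a half of $Q$ adds one {\sl layer} to the data: $S$ on the left half or $\cL$ on the right half. By \eqref{eq:tele}, $k_Q$ is the sum of the conditional expectations of its two children.

In case (b), couple $S$ and $\cL$, block by block, with independent copies $S^i,\cL^i$ that agree with them near $I_i^2$, up to distance $10D$. Define $k_Q^\otimes$ as the difference of the two products in \eqref{eq:cluster}, for duration $|Q|$ and data $(f_i\star S^i_{0,s},\cL^i_{s',1}\star g_i)$. It obeys the same recursion. Put $\Delta_Q=k_Q$ in case (a) and $\Delta_Q=k_Q-k_Q^\otimes$ in case (b).

Call a layer of length $2^{-j}$ good if its couplings succeed and each of its kernels, between any two of its times, is at most
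\[
\tfrac1{100}2^{-j/6}\bigl(D\vee|y|^{1/4}\ind_{|y|>R^4}\bigr)-|x-y| .
\]
In case (a) require also that its value at $(x,x)$ is at least $-\frac1{100}2^{-j/6}D$. By (A1) and (A2), a layer is bad with probability at most $CR^C\exp(-(2^jD)^{a'})$.

Expand $\Delta_{[0,1]}$ along the tree, and stop each branch at its first bad layer. By (A3), at level $j$ we have $|\Delta_Q|\le\eta t^{-c}(2^jR\,\Xi)^C$ with $\Xi$ light. By the Cauchy--Schwarz inequality, the stopped branches contribute at most $\mathcal E$.

Now consider a single block $Q$ all of whose layers are good. Insert a good block of $S$ or of $\cL$ in $Q$. In case (a) the constant path at $x$ has positive total weight for both choices. In case (b), take a path whose total weight, including $f$ and $g$, is positive. By the decay of $f$ it stays in $[-R^4,R^4]$. So its own weight is at most $D/2$ minus its diameter. Its endpoints therefore lie in one $I_i$, and for $m\ge2$ its diameter is at most $8D$. Thus, for either choice of the inserted block, the event for $(f,g)$ is the intersection of the events for $(f_i,g_i)$. So $Q$ contributes no more than twice the probability of a bad block. Since $t_0\le\eta^{10}$, these terms also add up to at most $\mathcal E$.

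For a multiple of $t$, start the expansion from intervals of length $t$.
\end{proof}

For a small dyadic $s$ put
\[
\gamma=c/(2BK),\qquad D=s^{-\gamma},\qquad w=\lceil D^B\rceil,\qquad B=4A_0+20 .
\]
Let $F,g\in\cD(s^{-1/30})$. Only $|y|\le s^{-1/10}$ matters below, since elsewhere $\sup F+g(y)\le-1$. Pass to $s$-units and cut this region into {\sl windows} of $w$ unit cells. Mark one maximizer of $g$ in each cell. The pair $(F,g)$ is {\sl high} if $F+g>2D$ at a marked point. A window is {\sl active} if $F+g>-2D$ at one of its marked points. Given an integer $\Lambda$, the pair is {\sl tame} if

\smallskip

(T1) $F(x)-F(y)\le D-1+|x-y|/4$ for all $x$ and all marked $y$, and

(T2) the pair is high, or each run of active windows has length at most $\Lambda$.

\smallskip

For a tame pair that is not high, Lemma \ref{lm:loc}(b) applies to the runs enlarged by $w/3$. After a translation, and a transfer of a constant from $F$ to $g$, the data on one run have size $O(w)$. Hence for $s\ge\eta$ and every $\ell$, a tame pair satisfies
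\be\label{eq:tame}
|k_s(F,g)|\le C\eta s^{-2c}\,(\text{number of runs})\,\ind\{\text{not high}\}+C\eta s^\ell .
\ee

\begin{lemma}\label{lm:tame}
For every $\ell$ there is $\Lambda$ with this property. Let $f,g\in\cD(R)$, $1/R\le t\le2$, $s\le R^{-100}$ and $F=f\star\cL_{0,t}$. With probability at least $1-Cs^\ell$ the pair $(F,g)$ is tame, and is high or has at most $\Lambda$ active windows in all. The probability that it has an active window and is not high is at most $CR^Cs^{3/10}$.
\end{lemma}

\begin{proof}
By (F1), outside a negligible event, $F\in\cD(s^{-1/30})$ and $F\ge-s^{-1/4}$ on the relevant region. There, for $s\le|x-y|\le1$,
\[
|F(x)-F(y)|\le D^{1/4}|x-y|^{1/2}+s^{-1/8}|x-y| .
\]
This gives (T1), even with $D/2$ in place of $D$.

Choose $s'$ so that a window has length $D$ in $s'$-units. Condition on $F^\circ=f\star\cL_{0,t-s'}$, which has the same regularity. Let $Z_i$ be the maximum of $F+g$ over the marked points of window $i$, in $s$-units. Up to a negligible event, $Z_i$ involves $F^\circ$ only on that window and its neighbors. By (F2) we may take the $Z_i$ in one residue class modulo 4 to be independent.

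For each $i$, either $\Pv\{|Z_i|\le2D\}$ is negligible, or the local data have size at most $D^2$ in $s'$-units. In those units the height $2D$ becomes $O(D^{1-(B-1)/2})$. So \eqref{eq:hazard} with $u=D$ gives
\[
\Pv\{|Z_i|\le2D\}\le D^{-1}p_i+\text{negligible},\qquad p_i=\Pv\{Z_i>2D\}.
\]
Up to a negligible term, the probability that at least $j$ windows of the class are active and none is high is therefore at most
\[
\sum_{|U|=j}\ \prod_{i\in U}D^{-1}p_i\prod_{i\notin U}(1-p_i)\le D^{-j}.
\]
Take $j\ge\ell/\gamma$ and $\Lambda=4j$. Under (T1), the last event of the lemma forces $|F\star g|\le4Ds^{1/3}$ in the original units, and Lemma \ref{lm:dens} applies.
\end{proof}

By time reversal, \eqref{eq:tame} and Lemma \ref{lm:tame} also hold with the two arguments exchanged. Next we replace the weight $R^K$ by a power that does not depend on $K$.

\begin{lemma}\label{lm:poly}
There is an absolute $A$ such that $|k_t(f,g)|\le C\eta(R/t)^A$ for all dyadic $t\in[t_0,1]$ and $f,g\in\cD(R)$.
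\end{lemma}

\begin{proof}
Let $\mathrm B(\theta)$ be this statement with $\eta^\theta$ in place of $\eta$. In proving it we may assume that $R/t$ is below a small absolute power of $1/\eta$, since $|k|\le1$.

{\sl Step 1.} Let $t$ be a multiple of a dyadic $\tau$. We claim that
\be\label{eq:sand}
|\Ev k_t(f,\cL_{0,\tau}\star g)|\le C\eta(R/\tau)^{A_1}.
\ee
Expand by \eqref{eq:tele} into blocks of length $s\asymp(\tau/R)^{200}$. In each term the second argument has passed through a layer of $\cL$ of length at least $\tau$. By Lemma \ref{lm:tame} the pair is tame outside an event of probability $Cs^\ell$, and then \eqref{eq:tame} bounds the term by $C\eta s^{-2}$. On the exceptional event use (A3), with $\ell$ large in terms of $K$.

{\sl Step 2: $\mathrm B(\theta)$ holds for an absolute $\theta>0$.} Take $\tau\asymp\eta^{1/(2A_1)}$ with $\sqrt\tau$ dyadic. Put $Z_t=f\star S_{0,t}\star g$ and $Z_t'=f\star S_{0,t}\star\cL_{0,\tau}\star g$, with $\cL$ independent of $S$. Outside a negligible event,
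\be\label{eq:ZZ}
Z'_{t-\sqrt\tau}-\tau^{1/10}\le Z_t\le Z_t'+\tau^{1/10}.
\ee
For the right inequality, cross the $\cL$ layer vertically at the maximizer for $Z_t$. For the left one, join the maximizers of $f$ and $g$ by a straight line, and cut it into pieces of slope at most 1 in their own units. By (A1) this gives $Z'_{t-\sqrt\tau}\ge-\tau^{-1/10}$. So the optimal path for $Z'_{t-\sqrt\tau}$ moves at most $\tau^{1/3}$ in the $\cL$ layer. By (A1), the independent layer $S_{t-\sqrt\tau,t}$ makes the same move at cost at most $\tau^{1/8}$.

Now \eqref{eq:sand}, \eqref{eq:ZZ}, Lemma \ref{lm:dens} and the continuity of $\cL$ in time give $\mathrm B(\theta)$ with $\theta=1/(20A_1)$.

{\sl Step 3: $\mathrm B(\theta)$ implies $\mathrm B(2\theta\wedge1)$.} Expand $k_t$ into blocks of length $s\asymp(t/R)^{200}$. Blocks in the first half of $[0,t]$ are treated as in Step 1. For a block in the second half, condition on the second argument. The first is $F=f\star S_{0,t'}$ with $t'\ge t/2$.

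Apart from a negligible event, failure of tameness is covered by an absolute power of $1/s$ events of two kinds. The first kind says that, for a given marked $y$ and integer $r$, we have $F(y)\le r$ and $\sup_x\{F(x)-|x-y|/4\}>r+D-2$. The second says that $\Lambda+1$ given consecutive windows are active and the pair is not high. Each is a Boolean combination of at most $\Lambda+2$ events of the form $\{F\star g'\le0\}$, and events of that form are closed under intersection. By $\mathrm B(\theta)$, \eqref{eq:tele} and Lemma \ref{lm:tame}, tameness fails with probability at most $Cs^\ell+C\eta^\theta s^{-A'}$. Here $A'$ depends only on the exponent in $\mathrm B(\theta)$.

On that event, up to negligible terms, $|k_s|\le C\min(\eta s^{-CK},\eta^\theta s^{-A'})$. For large $\ell$ its contribution is at most $C\eta+C\eta^{2\theta}s^{-2A'}$. This proves the implication. An absolute number of repetitions gives $\mathrm B(1)$.
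\end{proof}

Let $\cV$ be the linear space of families $\kappa=(\kappa_t)$, indexed by dyadic $t\le1$, with the following properties. Each $\kappa_t$ is continuous on every $\cD(R)^2$. It is invariant under translations and under $(f,g)\mapsto(f+r,g-r)$. In $t$-units $\|\kappa_t\|\le Ct^{-c}$. Lemma \ref{lm:loc} holds for $\kappa$ with $\eta=1$ in $\mathcal E$, and with the difference of products replaced by
\be\label{eq:lincl}
\sum_i\kappa_t(f_i,g_i)\prod_{j\ne i}P_t(f_j,g_j).
\ee
Finally, $\kappa$ solves the linearized equation
\be\label{eq:lin}
\kappa_{2t}(f,g)=\Ev\kappa_t(f\star\cL_{0,t},g)+\Ev\kappa_t(f,\cL_{0,t}\star g).
\ee

\begin{proposition}\label{pr:comp}
Let $K>A$. Every sequence of block models with accuracies $\eta\to0$ has a subsequence along which $\|k_t/\eta-\kappa_t\|\to0$ for all dyadic $t\le1$, with $\kappa\in\cV$.
\end{proposition}

\begin{proof}
Fix $R$, $t$ and a small dyadic $\tau$. Take $s=\tau$ in Lemma \ref{lm:tame}. Its exceptional events are covered by finitely many Boolean combinations as above. Hence as $\eta\to0$ its bounds become valid for $F=f\star S_{0,t-\tau}$. With \eqref{eq:tame} and (A3) this gives, uniformly on $\cD(R)^2$,
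\be\label{eq:thin}
\limsup\ \eta^{-1}\Ev|k_\tau(f\star S_{0,t-\tau},g)|\le C(R/t)^C\tau^{1/4}.
\ee
Use this and its time reversal to replace the last and the first layer of length $\tau$ by $\cL$. We obtain
\[
\eta^{-1}k_t(f,g)=\eta^{-1}\Ev k_{t-2\tau}(f\star\cL_{0,\tau},\cL_{t-\tau,t}\star g)+O(\tau^{1/4})+o(1).
\]
By Lemma \ref{lm:loc}(b) with $m=1$, we may restrict both arguments on the right to a large fixed interval, at a uniformly small cost. The integrand is bounded by a fixed power of their sizes. By Lemma \ref{lm:feller} the expectation is then equicontinuous in $(f,g)$.

So a subsequence of $k_t/\eta$ converges uniformly on each $\cD(R)^2$ to a continuous limit. Lemma \ref{lm:poly} upgrades this to convergence in norm. Since $k_t\to0$, we have $f\star S_{0,t}\Rightarrow f\star\cL_{0,t}$, and \eqref{eq:tele} turns into \eqref{eq:lin}. The other properties pass directly to the limit.
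\end{proof}

\section{The linearized equation}\label{sc:lin}

\begin{proposition}\label{pr:liou}
If $K$ is large, then $\dim\cV\le4$.
\end{proposition}

The idea is to test $\kappa$ against Brownian data. Then $\kappa_s$ acts as a small defect in an absorbing wall, and only four moments of the defect can be seen from far away.

\begin{proof}
For $b$ finite at finitely many points, one of them the origin, let $\nu_b=\ind\{f\ge b\}\nu$. This is a finite measure under which the size is light. Fix $b,b'$, a dyadic $t$, and put
\[
\mathcal I(\kappa)=\iint\kappa_t\,d\nu_b\,d\nu_{b'} .
\]
Fix a small $\tau$. By \eqref{eq:lin}, expand $\kappa_t$ into two end blocks of length $\tau$, and blocks of length $s\ll\tau$ between them. As in \eqref{eq:thin}, the end blocks contribute $O(\tau^{1/4})$. We shall show that each remaining term satisfies
\be\label{eq:rank}
\Ev\kappa_s(F,G)=\sum_{l=1}^4a_l(\kappa_s)B_l+O_\tau(s^{5/4}).
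\ee
Here the $a_l$ are linear functionals that do not depend on $b,b',t,\tau$ or on the block. The $B_l$ do not depend on $\kappa$.

This suffices. Given five elements of $\cV$, choose for each $s$ a combination, with a unit vector of coefficients, on which all $a_l$ vanish. Let $s\to0$ along a subsequence on which the coefficients converge, and then let $\tau\to0$. The limiting combination has $\mathcal I=0$ for all $b,b',t$. The sets $\{f\ge b\}$ form a generating $\pi$-system, so this combination vanishes $\nu\otimes\nu$-almost everywhere. Every point of $\cD(R)$ is in the support of the restriction of $\nu$ to $\cD(R+2)$. By continuity the combination vanishes identically.

It remains to prove \eqref{eq:rank}. Put $\zeta=ws^{1/3}$. We write $\lesssim$ for inequality up to a constant times an absolute power of $w$.

{\sl Step 1: localization.} By Lemma \ref{lm:dual} and \eqref{eq:adj}, up to a constant factor $(F,G)$ has distribution $\nu\otimes\nu$ restricted to lie above two independent random barriers. Each barrier is a maximum of finitely many parabolic Airy processes with time parameter at least $\tau$.

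Let $F'=F\star\cL_{0,s}$, with a fresh landscape. Shift the grid of windows by a uniform offset. Up to a negligible error, $\kappa_s(F,G)$ is given by \eqref{eq:lincl} over the enlarged runs $I_i$, or is zero if the pair is high. By (F1) and (F2), the product over $j\ne i$, with the requirement that the pair is not high off $I_i$, can be replaced by the conditional probability that $F'+G\le0$ off $I_i$. Index the runs by their left endpoint $x$, and let $J_x$ be the interval of radius $3\Lambda ws^{2/3}$ about $x$. We get
\be\label{eq:insert}
\Ev\kappa_s(F,G)=\int\frac{dx}{ws^{2/3}}\ \Ev\bigl[\Psi_x\,\ind\{F'+G\le0\text{ off }J_x\}\bigr]+\text{negligible}.
\ee
Here $\Psi_x$ is $\kappa_s$ of the data on the enlarged run $I$ that starts at $x$. It is set to zero if there is no such run of length at most $\Lambda$, if the pair is high on $I$, or if $F'+G\le0$ fails on $J_x\setminus I$.

At a negligible cost we also set $\Psi_x=0$ unless $F$, $F'$ and $-G$ stay within $\zeta$ of $F'(x)$ on $J_x$. Then $|\Psi_x|\le Cs^{-2c}$. The variable $\Psi_x$ is linear in $\kappa_s$ and depends only on the three paths in $J_x$. It is covariant under translations, and unchanged when $F$, $F'$ and $-G$ are raised together. We may also restrict $|x|$ and $|F'(x)|$ to be at most $D$.

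{\sl Step 2: reversal.} Apply Lemma \ref{lm:dual} to the pair $(F,F')$. Now $(F',G)$ has distribution $\nu\otimes\nu$ restricted to $F'\ge\mathsf b$ and $G\ge\mathsf b'$, for barriers of the same kind. Moreover $F=F'\diamond\tilde\cL$, where $\tilde\cL$ is the last layer, of length $s$, in $\mathsf b$. Up to a negligible event, $F|_{J_x}$ involves $F'$ and $\tilde\cL$ only over $2J_x$, and that part of $\tilde\cL$ is independent of $\mathsf b$ off $4J_x$. Also both barriers have modulus $D^2|x-x'|^{1/2}$ at distances between $s$ and 1, on the region that matters.

Use the coordinates $y=-(F'+G)$ and $z=F'-G$. Let
\[
d(x,z)=\min\{z/2-\mathsf b(x),\,-z/2-\mathsf b'(x),\,1\}
\]
measure the distance to the barriers along the wall $y=0$. Where $d\ge C\zeta$, the barriers impose nothing inside $4J_x$, and we can average over $\tilde\cL$ there. This replaces $\Psi_x$ by a function $\bar\Psi_x$ of $(F',G)|_{4J_x}$ with the same bound and symmetries. We include in it the constraint $y\ge0$ on $4J_x\setminus J_x$, and a bound $C\zeta$ on oscillations.

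By the Markov property, the rest of the integrand is $\mu\otimes\mu$ inside $4J_x$, times weights $u_-$ and $u_+$ at its two ends. The weight $u_\pm(x,y,z)$ is $e^{y\mp2x}$ times a probability. It is the probability that two Brownian paths with drift $-2$, run from $x$ toward $\pm\infty$, stay above their barriers and keep $y\ge0$. Away from the barriers,
\be\label{eq:heat}
\pm\partial_xu_\pm+2(\partial_y^2+\partial_z^2)u_\pm=0,\qquad u_\pm|_{y=0}=0 .
\ee

{\sl Step 3: the barriers repel.} Let $M_\pm(x,z)$ be the supremum of $u_\pm$ over the parabolic box of radius $C(d\vee\zeta)$ about $(x,0,z)$. We claim that for $|x|,|z|\le CD$ and $r\ge\zeta$,
\be\label{eq:repel}
\Ev[M_-M_+;\ d\le r]\lesssim r^5 .
\ee
Suppose $d\le r<1$ and $M_-M_+>0$. Then one of the Airy processes in the barriers is within distance $\lesssim r$ of the corresponding path. That process and the two Brownian paths give three paths that must stay ordered, with slack $\lesssim r$, on each side of $x$. Consider an interval of length $D^{-2}$, on which the slope of the parabola is harmless. For three Brownian motions the Karlin--McGregor formula gives probability $\lesssim r^3$ on each side. By (F4) and H\"older's inequality, the true probability is $\lesssim r^5$.

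We also note that $\Ev M_-M_+$ is negligible when $|x|\vee|z|\ge D/2$. This is because the paths must satisfy $\mathsf b(0)\le F'(0)\le-G(0)\le-\mathsf b'(0)$.

{\sl Step 4: expansion.} Let $\chi(x,z)$ be the indicator of $\{d\ge D^3\zeta,\ |x|,|z|\le D\}$, mollified on the parabolic scale $\zeta$. The integral over $y$ has length $O(\zeta)$. So by \eqref{eq:repel}, the part of \eqref{eq:insert} weighted by $1-\chi$ is
\be\label{eq:err}
\lesssim s^{-2c}\,s^{-2/3}\,\zeta\cdot\zeta^5\lesssim s^{4/3-2c}.
\ee
On the support of $\chi$, the odd extension of $u_\pm$ solves \eqref{eq:heat} in a box of radius $\gtrsim d$. Put $U_\pm=\partial_yu_\pm|_{y=0}$. By interior estimates, for $|x'|^{1/2},|y|,|z'|\le C\zeta$,
\begin{align*}
u_\pm(x+x',y,z+z')={}&y\bigl(1+z'\partial_z+\tfrac12z'^2\partial_z^2+x'\partial_x\bigr)U_\pm\\
&+\tfrac16y^3\bigl(\mp\tfrac12\partial_x-\partial_z^2\bigr)U_\pm+\mathrm{Rem}_\pm,
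\end{align*}
with $|\mathrm{Rem}_\pm|\lesssim M_\pm(\zeta/d)^4$. Multiply the two expansions and keep the terms of parabolic degree at most 4. The remainder is $\lesssim M_-M_+(\zeta/d)^5$. Summing \eqref{eq:repel} over dyadic values of $d$ shows that it too contributes at most \eqref{eq:err}.

Integrate the retained terms against $\bar\Psi_x$. By its symmetries, the coefficients do not depend on $x$ or $z$. They are linear in $\kappa_s$. Integrate by parts in $x$ and $z$ to move every derivative onto $U_+$. Terms in which a derivative falls on $\chi$ are again bounded by \eqref{eq:err}. What is left is a combination of the four numbers
\[
B_l=\Ev\iint\chi\,U_-\,\mathsf D_lU_+\,dx\,dz,\qquad \mathsf D_l\in\{1,\partial_z,\partial_z^2,\partial_x\},
\]
multiplied by the constants from Lemma \ref{lm:dual}. Since $w\le2s^{-c/(2K)}$, the bound \eqref{eq:err} is $O(s^{5/4})$ for large $K$. This proves \eqref{eq:rank}.
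\end{proof}

For small $v\in\bR^4$ let $P^v_t$ be defined like $P_t$, from the landscape
\[
e^{v_1}\cL\bigl(e^{v_2}(x-v_3s),s;\,e^{v_2}(y-v_3t),t\bigr)+v_4(t-s).
\]
These are exactly the changes produced by adjusting $\pi$ in \eqref{eq:scale}.

\begin{theorem}\label{th:stab}
There is a linear isomorphism $v\mapsto\kappa^v$ from $\bR^4$ onto $\cV$ such that $\|P_t^v-P_t-\kappa_t^v\|=o(|v|)$. For each $t$ the map $v\mapsto\kappa_t^v$ is injective. Consequently, for block models with accuracies $\eta\to0$, along a subsequence there is $v$ such that $k_t/\eta\to\kappa^v_t$ and
\[
\bigl\|\Pv\{f\star S_{0,1}\star g\le0\}-P_1^{\eta v}(f,g)\bigr\|=o(\eta).
\]
\end{theorem}

\begin{proof}
Let $\eta(r)=r+\sup_{|v|\le r}\|P_1^v-P_1\|$. It tends to 0 with $r$. For $|v|\le r$ the modified landscape is a block model of accuracy $\eta(r)$, since passing to $t$-units does not increase $|v|$.

Average $P_t^v(f,g)$ over finitely supported $f,g$ whose positions and heights have a smooth compactly supported density. The parameter $v$ acts on positions and heights by an affine map, so the average is smooth in $v$. Such averages determine a continuous function of $(f,g)$.

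If $\eta(r)/r$ were unbounded, Proposition \ref{pr:comp} would produce a limit with $\|\kappa_1\|=1$ and with all these averages zero. Hence $\eta(r)=O(r)$. The same proposition shows that the difference quotients are precompact. The averages identify their limit $\kappa^v$ and show that it is linear in $v$. For one-point data, $P^v_t$ is the Tracy--Widom distribution function of an explicit expression. Its four derivatives in $v$ are linearly independent functions of height and displacement. So $v\mapsto\kappa_t^v$ is injective. By Proposition \ref{pr:liou}, $v\mapsto\kappa^v$ is onto $\cV$.
\end{proof}

\section{Trails and the induction hypotheses}\label{sc:hyp}

We return to the particle system. Let $\pi^0=(H^0,V^0,\alpha^0,\beta^0)$ be the constants of $(p,q)$-ASEP at density $\rho$.

\medskip

{\bf Scales and frames.}
Fix a large $n_*$. Its multiples are the {\sl grid times}. The scales are $n=n_*N$ with $N$ dyadic. Put
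\[
\eta_n=N^{-c},\qquad r_n=n^{2/3}N^{1/12},\qquad \sigma_n=N^{\gamma_0},\qquad\gamma_0=1/(400A).
\]
A {\sl frame} at scale $n$ is the system of coordinates \eqref{eq:scale} with $T=n$, centered at any point at a grid time, and followed by a shear \eqref{eq:shear}. Parameters are compared by
\[
|\pi-\pi'|_n=n^{2/3}|H-H'|+n^{1/3}|V-V'|+|\alpha-\alpha'|+|\beta-\beta'| .
\]

\medskip

{\bf Families.}
Heights are now allowed any real additive constant. For $\bo=(x,s)$ let $W(\bo;\cdot)$ be the height process started at time $s$ from the wedge $-|\cdot-x|$.

Besides the basic clocks we allow one auxiliary system, obtained by resampling the clocks outside a deterministic region. A {\sl family} at scale $n$ consists of at most $n^{10}$ height processes and all their vertical translates. Each is started at a deterministic grid time from a deterministic state, and is driven by one of the two systems. A member is {\sl basic} on a set if it uses the basic clocks there. In a frame, a member is {\sl inner} if it is basic within lattice distance $\frac34r_n$ of the time axis.

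\medskip

{\bf Trails.}
Let $h,h'$ be members and $\bar h=h\vee h'$. A space-time point is {\sl damaged} if $h\ne h'$ there. Given a damaged point $\bz$, take the nearest line $x=i+V^0t$, $i\in\bZ$. Form the parallelogram of half-width $\lceil n_*^{2/3}\rceil$ about it, from the time of $\bz$ back to the preceding grid time. Its boundary consists of the bottom and two side layers of thickness $2r_0+2$. A boundary point is {\sl eligible} if it lies on the bottom, or precedes $\bz$ by a unit of time, or precedes a ring that acts on the site of $\bz$ no later than $\bz$.

If $h$ and $h'$ are basic in the parallelogram, the damage at $\bz$ can be followed back through the rings to an eligible damaged point. Among all eligible damaged points, the {\sl predecessor} of $\bz$ is one that maximizes $\bar h(\bo)+W(\bo;\bz)$, with ties broken by a fixed rule. Here $W$ is computed with the clocks of the member that is lower at $\bz$.

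A {\sl trail} is a sequence of successive predecessors. Its {\sl increment} is the change of $\bar h$ along it, forward in time. It is {\sl admissible} at scale $n$ if both members are basic within distance $r_n$ of it. The pair $(h,h-2)$ is damaged everywhere, and its trails serve as geodesics of $h$.

Each sideways step uses up a unit of time, or a ring near one of boundedly many lines. The usual count of chains of rings therefore shows that trails reach each grid time in finitely many steps. It also shows that, for any rates, all trails of duration $n$ from a given site have length and increment at most $n^4u$, outside an event of probability $Ce^{-u}$.

For a family at scale $n$ define two kernels. Let $S_*(\bo;\bz)$ be the least value of $h(\bz)-h(\bo)$, over members that are basic within $r_n$ of the segment from $\bo$ to $\bz$. Let $S^*(\bo;\bz)$ be the largest value of
\[
(\text{increment from }\bo'\text{ to }\bz)-(\text{lattice distance from }\bo\text{ to }\bo'),
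\]
over admissible trails and points $\bo'$ at the time of $\bo$. If the family contains the wedge at $\bo$, then $S_*\le W\le S^*$. In a frame define the following.

\smallskip

$\bullet$ $X$ is the least nonnegative number with two properties, for all $0\le s\le t\le1$ and $|y|\le1$. An admissible trail between $(x,s)$ and $(y,t)$ has increment at most $X-2|x-y|$. And $S_*(x,s;y,t)\ge-X$ whenever $|x-y|\le2(t-s)$.

$\bullet$ $E=\sup_{|x|,|y|\le1}(S^*-S_*)(x,0;y,1)$.

$\bullet$ The frame {\sl heals} if the following holds for all inner members $h,h'$ present at time 0. Let $\bz,\bz'\in[-1,1]\times\{\frac12\}$ be within $\delta_0$ of each other, and let $\by\in[-1,1]\times\{1\}$. Suppose $h(\by)-h(\bz)\le W(\bz;\by)+\delta_0$, and the same with $h'$ for $h$, with $\bz'$ for $\bz$, and with both. Then $(h-h')(\bz)=(h-h')(\bz')$.

\smallskip

The hypotheses at scale $n$ concern a parameter $\pi_n$. They are required for every family, and every frame with parameter $\pi_n$ and shear $|\sigma|\le\sigma_n$.

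\smallskip

(H1) $|\pi_n-\pi_{n/2}|_n\le C_1\eta_n$. If $\sigma=0$, then $\|\Pv\{f\star W_{0,1}\star g\le0\}-P_1\|\le\eta_n$.

(H2) $\Pv\{X>u\}\le\exp(-u^{a_0})$ for $u\ge u_0$.

(H3) $\Pv\{E>uN^{-1/4}\}\le\exp(-u^{a_1})$ for $u\ge1$, where $a_1=a_0\gamma_0/4$.

(H4) The frame heals with probability at least $1-q_0$.

\smallskip

The constants are chosen in this order. First $K$ is large and $q_0$ is small, both absolutely. Then $a_0<1/40$ and $\delta_0$ are small, and $u_0$ and $C_1$ are large. Then $N_0$ is large.

\begin{proposition}\label{pr:step}
Let $N>N_0$. Suppose {\rm(H1)--(H4)} hold at all scales $n_*N'$ with $N_0^{1/2}\le N'<N$, with parameter $\pi^0$ for $N'\le N_0$. Then they hold at scale $n_*N$ for some $\pi_n$. Here $N_0$ does not depend on $n_*$ or on the rates.
\end{proposition}

\begin{proposition}\label{pr:base}
If $n_*$ is large and then $\e$ is small, {\rm(H1)--(H4)} hold with parameter $\pi^0$ for $N_0^{1/2}\le N\le N_0$.
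\end{proposition}

\section{The induction step}\label{sc:step}

To prove Proposition \ref{pr:step} it suffices to take any sequence of instances with $N_0\to\infty$, and to verify the conclusion along a subsequence. Limits in this section refer to such a sequence.

For $m<n$ we have $|\pi_{n/2}-\pi_m|_m\le C\eta_m$, and $\eta_m\sigma_m^2\to0$. So frames built from the two parameters differ by $o(1)$, which we absorb. A frame at scale $n/M$ that covers one of the $M$ equal parts of $[0,1]$ is called a {\sl subframe}. We may add to a family all the wedges we need. It is then covered by $M^C$ families at scale $n/M$, in such a way that any three members lie in a common one. Hence (H2) and (H3) hold in each subframe, conditionally on the past, with an extra factor $M^C$.

\subsection{Proof of (H1)}

Use the parameter $\pi_{n/2}$. Take $t_0\asymp N^{-1/5}$ dyadic, $T=t_0n$ and $\theta=\gamma_0/10$. Consider all scales from $T$ to $n/2$, all integer shears up to $\sigma_T$, and all positions within $N^3$ of the origin. Outside an event of probability $\exp(-N^{a'})$, all these frames have $X\le N^\theta$, and $E$ at most $N^\theta$ times the threshold in (H3).

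Take a dyadic $t\ge t_0$, and points $(x,0)$, $(y,t)$ whose slope in $t$-units is at most $\sigma_T/2$. Follow the trail of the wedge at $x$ back from $(y,t)$. Suppose it has slope $\sigma$ on a dyadic time interval, in the units of that interval. The straight line shows that its increment there is at least $-\sigma^2-CN^\theta$. The bounds for the two halves, in frames of shear about $2^{-1/3}\sigma$, show that it is at most $-\sigma^2+CN^\theta$ minus the deviation of its midpoint. So both halves have slope at most $2^{-1/3}|\sigma|+CN^\theta$.

By induction, the slope is at most $\sigma_T/2$ on every interval of length $t_0$. Since $S_*\le W\le S^*$ on those intervals, $W_{0,t}(x,y)$ differs from the composition of the $W$-blocks of length $t_0$, restricted to such slopes, by at most
\be\label{eq:blockerr}
CN^\theta t_0^{-2/3}(t_0N)^{-1/4}\le N^{-1/20}
\ee
in $t$-units. Between any two points the composition exceeds $W$ by no more than this.

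Now cut space into unit cells in $t_0$-units, with a uniform offset for each block. For $x$ in a given cell, recompute the $W$-block with the clocks resampled beyond distance $3r_T$ of that cell. Use fresh randomness for each cell. Set the kernel to $-\infty$ at slopes above $\sigma_T/2$. Apply (H3) with each of the two clock systems in the role of the basic one. This shows that the change again costs at most \eqref{eq:blockerr}.

Call the resulting block model $S$. It satisfies (A2), because it has a finite range of dependence of order $t_0^{1/3}$. It satisfies (A1) by comparison with $W$ and (H2). On the exceptional event use (H2) block by block, which loses only a power of $N$.

For $R>\eta_n^{-1/K}$ the bounds in (A3) and (H1) are trivial. For smaller $R$ and large $K$, the maximizing pairs have slope below $\sigma_T/2$. So \eqref{eq:blockerr}, Lemma \ref{lm:dens} and (H1) at scale $tn$ give (A3) for $t\le1/2$, with $\eta=\eta_n$. The change of parameters is covered by Theorem \ref{th:stab}. For $t=1$ use \eqref{eq:tele}.

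By Theorem \ref{th:stab}, along a subsequence $k_t/\eta_n\to\kappa^v_t$. By (H1) at scale $n/2$, $\|\kappa^v_{1/2}\|\le2$ in $\frac12$-units. So $|v|$ is bounded by a constant that does not depend on $C_1$. This determines $C_1$. Choose $\pi_n$ so that $P^{\eta_nv}$ becomes $P$ in the new coordinates. Then the norm in (H1) is $o(\eta_n)$ for $S$, and by \eqref{eq:blockerr} for $W$, over sizes $R\le\eta_n^{-1/K}$. This proves (H1).

\subsection{Convergence to the landscape}

Take any families, and any frames with $|\sigma|\le\sigma_n$. Extend $\cL$ to equal times by 0 on the diagonal and $-\infty$ off it.

\begin{lemma}\label{lm:conv}
Along a subsequence there is a coupling with $\cL$ in which, almost surely, the following hold uniformly on bounded sets. Inner members satisfy $h(\bz)-h(\bo)\ge\cL(\bo;\bz)-o(1)$ when the duration is bounded below. Trails of inner members between points converging to $\bo,\bz$ have increments with upper limit at most $\cL(\bo;\bz)$. In particular $W\to\cL$.
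\end{lemma}

\begin{proof}
Consider a bounded region. With probability tending to 1 as $M\to\infty$, uniformly in $n$, all its subframes parallel to the time axis have $X\le M^{1/12}$. Then over durations at most $1/M$ we have two estimates. Trail increments are at most $CM^{-1/4}-M^{1/3}|x-y|$. Increments of members at bounded slopes are at least $-CM^{-1/4}$. A union bound over distant subframes also gives, for each large $M$,
\be\label{eq:far}
\text{trail increment}\le\Xi_M-M^{1/3}|x-y|
\ee
for bounded $y$ and all $x$, with $\Xi_M$ light.

For fixed $M$, (H3) gives $S^*-S_*\to0$ in all subframes of bounded position and relative slope. So at times in $M^{-1}\bZ$ both claims hold with $W$ in place of $\cL$. In particular $W$ satisfies the reverse triangle inequality up to $o(1)$.

Fixed finitely supported data have size $O(\sigma_n^2)$ in the unsheared frame. Also $\eta_n\sigma_n^{2A}\to0$. By Lemma \ref{lm:poly} and \eqref{eq:blockerr}, $W$ has the transition probabilities $P_t$ in the limit.

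The two short time estimates and the triangle inequality squeeze $W(\bo;\bz)$ between its values at nearby grid points, one pair with earlier start and later end, the other with later start and earlier end. Those two values are ordered up to a small error and have nearly the same law. So they are close in probability. This gives tightness in the locally uniform topology, and extends both claims to all times.

A limit of $W$ has independent increments and satisfies the composition law. From every initial state it produces the KPZ fixed point. By \cite[Theorem 1.1]{DZ}, a field with independent increments, the triangle inequality and KPZ fixed point marginals is the directed landscape.
\end{proof}

It follows that a bounded trail of positive duration converges, along subsequences, to a geodesic, and that its increments converge to those of $\cL$.

\subsection{Large values of $X$ and $E$}

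Take $M=2^{36}$. Let $X_j(i)$ belong to the subframe in the $j$th time interval at integer position $i$, and put $Y_j=\sup_i(X_j(i)-|i|/M)_+$. Cut trails and straight lines at the times $j/M$. The subframes charge more for displacement than the frame does, and the surplus pays for $|i|/M$. Hence
\[
X\le C+2M^{-1/3}\sum_{j\le M}Y_j .
\]
If $X>u$ and $u$ is large, then one $Y_j$ exceeds $2u$, or two of them exceed $u/M$. So
\be\label{eq:twobig}
\Pv\{X>u\}\le Cu^C\bigl[\exp(-(2u)^{a_0})+\exp(-2(u/M)^{a_0})\bigr].
\ee
Since $2M^{-a_0}>1$, this gives (H2) for $u$ above a constant $u_1$.

A trail that matters for $E$ has increment at least $-X$. So its total displacement at the times $j/M$ is at most $Z=C(X+\sum Y_j)$. Suppose $Z\le u\wedge N^{\gamma_0/2}$. Then each of its pieces lies in an allowed subframe, well within distance $r_n$ of its chord. Thus $E\le2M^{-1/3}\sum_jE_j$, where $E_j$ is a maximum over $Cu^2$ subframes. In the units of the frame, the threshold in (H3) for a subframe is $M^{-1/12}=1/8$ times that for the frame. The argument for \eqref{eq:twobig} now gives (H3) for $u_1\le u\le N$, after increasing $u_1$. For $u>N$ use $E\le2X$.

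For $u_0\le u\le u_1$, Lemma \ref{lm:conv} and the estimates in its proof bound $X$ asymptotically by the corresponding functional of $\cL$. That functional has an exponential tail, so (H2) follows for large $u_0$. To finish (H3) it remains to prove
\be\label{eq:goalE}
\Pv\{E>N^{-1/4}\}\to0 .
\ee

\subsection{Exact agreement and proof of (H4)}

Round a path to integer positions, in the units of a subframe, at the times $j/(2M)$. The positions at the middle and the end of each time interval determine a subframe. By (F3)(d), a geodesic segment that covers $l$ intervals produces one of at most $M^CC_2^l$ sequences of subframes, where $C_2$ is absolute. Take $q_0=1/(2C_2)$. By (H4), applied successively in time, the probability that for one of the $M^C$ families none of the subframes of such a sequence heals is at most $M^C2^{-l}$.

Include the indicators of healing in the coupling of Lemma \ref{lm:conv}. By the Borel--Cantelli lemma, almost surely every geodesic segment crosses a subframe that heals for any given pair of members, along a subsequence.

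\begin{lemma}\label{lm:sync}
Let $h,h'$ be inner members, and let $\bz,\bz'$ be convergent sequences of points. Consider the trails from $\bz$ and $\bz'$ of the pairs $(h,h-2)$, $(h',h'-2)$ and $(h+r,h')$, $r\in\bR$. Suppose they stay bounded, and that all their limits contain one geodesic segment $\Gamma$ of positive duration. Then $(h-h')(\bz)=(h-h')(\bz')$ eventually.
\end{lemma}

\begin{proof}
The first two kinds of trails and Lemma \ref{lm:conv} show that the increments of $h$ and $h'$ between interior points of $\Gamma$ converge to those of $\cL$. Take a healing subframe on $\Gamma$. By the lower bound of Lemma \ref{lm:conv} and the continuity of $\cL$, the premise of healing holds on a fixed small interval about $\Gamma$, at the middle time of the subframe. So $h+r=h'$ on that interval for some $r$. A trail of $(h+r,h')$ consists of damaged points and cannot cross the interval. Hence neither $\bz$ nor $\bz'$ is damaged for this pair.
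\end{proof}

To apply the lemma, suppose that for a later point $\by$ both members satisfy $h(\by)-h(\bz)\le\cL(\bz;\by)+\delta+o(1)$, with $\delta\le1$. By Lemma \ref{lm:conv}, each point $\bo$ of a trail from $\bz$, up to its exit from any bounded set, satisfies
\be\label{eq:ext}
\cL(\bo;\bz)+\cL(\bz;\by)\ge\cL(\bo;\by)-\delta-o(1).
\ee
By the parabolic bounds in (F1) this fails for distant $\bo$. So the trails stay bounded.

Consider the geodesics from time 0 to $\bz$ or $\bz'$ that satisfy \eqref{eq:ext}, where $\bz,\bz'$ are at time $1/2$ and within $\delta$ of each other. As $\delta\to0$, their limit points are initial parts of geodesics to a point $\by$ through a common point at time $1/2$. By (F3)(a,c) those limits share a segment. By (F3)(a), geodesics close enough to them share a slightly shorter one. By compactness, the hypothesis of Lemma \ref{lm:sync} holds for all choices of $\bz,\bz',\by$, once $\delta$ is below a positive random threshold that depends only on $\cL$. Choose $\delta_0$ below this threshold with probability more than $1-q_0/2$. This proves (H4).

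\subsection{Proof of \eqref{eq:goalE}}

Let $\Gamma$ be a geodesic from $(x,0)$ to $\by=(y,1)$, with $|x|,|y|\le1$. Call $t$ a {\sl merge time} if another geodesic from time 0 to $\by$ agrees with $\Gamma$ on $[t,1]$ and on no longer final interval. Call an interval $[j/M,(j+1)/M]$ {\sl clean} if it contains no merge time and is neither the first nor the last.

We claim that, with probability tending to 1 as $M\to\infty$, every such $\Gamma$ has at most $M^{1/20}$ intervals that are not clean. Let $\tau\in[1/M,1/4]$ be dyadic. By (F3)(a), geodesics with distinct merge times in $[\tau,2\tau]$ have distinct positions at time $\tau/2$. They pass through $\Gamma(2\tau)$ and $\Gamma(4\tau)$. So by (F1) they stay, up to time $4\tau$, in a window whose width in $\tau$-units is a power of $\log M$. By (F3)(b), shear invariance and a union bound, no such window contains more than $M^{1/30}$ of these positions. For merge times in $[1-2\tau,1-\tau]$ argue in the same way on $[1-4\tau,1]$. Summing over $\tau$ proves the claim.

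Now take a trail of a pair $(h,h')$, and a member $h''$, that realize a positive value of $E$. The increment of $h''$ is at most that of the trail. By Lemma \ref{lm:conv}, along a subsequence the trail converges to a geodesic $\Gamma$, and the increments of $h''$ along it converge to those of $\cL$. The same is true of the member, say $h$, that equals $\bar h$ at the start of the trail. It is true of $h'$ from the first time $j_*/M$ at which $h'\ge h$ on the trail. Before that time $\bar h=h$ at the points of the trail at times $j/M$.

Consider a clean interval that does not end at $j_*/M$. The members just listed satisfy \eqref{eq:ext} with $\delta=0$ at both of its ends. So all their trails from these two points converge to geodesics that merge into $\Gamma$ before the interval begins. By Lemma \ref{lm:sync}, $\bar h$ and $h''$ have exactly the same increment over the interval.

On each remaining interval the two increments differ by at most the value of $E$ in one of $M^C$ subframes. By (H3), with probability close to 1 for large $M$,
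\[
E\le(M^{1/20}+1)(\log M)^{2/a_1}M^{-1/12}N^{-1/4}<N^{-1/4}.
\]
This proves \eqref{eq:goalE}, and with it Proposition \ref{pr:step}. \qed

\section{Microscopic concavity and the initial scales}\label{sc:base}

Until the last paragraph of this section the process is ASEP. At each site, at rate $p$, the height is replaced by the maximum of the neighboring heights minus 1. At rate $q$ it is replaced by their minimum plus 1. Both operations are monotone. Hence $h(\bz)-h(\bo)\ge W(\bo;\bz)$, and $W$ satisfies the reverse triangle inequality.

The next lemma says that a small perturbation at $\bo$ is felt only where this inequality is nearly an equality.

\begin{lemma}\label{lm:label}
Let $b$ be a height process and $\bo=(x,s)$. Let $b^+$ start at time $s$ from $b_s\vee(b(\bo)+2-|\cdot-x|)$. There is $\vartheta<1$ such that for every later point $\bz$ and every $k\ge1$
\[
\Pv\bigl\{b^+(\bz)\ne b(\bz),\ \ b^+(\bz)-b^+(\bo)-W(\bo;\bz)\ge k\bigr\}\le C\vartheta^k .
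\]
\end{lemma}

\begin{proof}
For $q=0$ the dynamics preserves maxima and the event is empty. Let $q>0$.

Run also the sitewise minimum and maximum of the two particle configurations given at time $s$ by $b$ and by the wedge. Label the second class particles between them in order. Each of the processes $b$, $b^+$ and $b^+(\bo)+W(\bo;\cdot)$ occupies a subset of these particles. Encode the subsets by height functions $\hat b,\hat b^+,\hat w$ on the gaps between labels, with gap 0 at $x$. Initially
\[
\hat b(j)=|j|,\qquad \hat w(j)=2-|j|,\qquad \hat b^+=\hat b\vee\hat w .
\]
Differences of the original heights at a site equal differences of the new heights at the gap that contains the site.

Condition on the two extreme processes and on the times of all rings. A ring between two adjacent second class particles does not affect the extreme processes. So the directions of such rings remain independent, with probabilities $p$ and $q$. Thus $\hat b,\hat b^+,\hat w$ undergo ASEP updates on a deterministic schedule.

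Put $\lambda=\sqrt{p/q}$ and $\vartheta=2\sqrt{pq}$. An update at $j$ replaces $\Ev\lambda^{\hat b(j)}$ by $\vartheta$ times the average of its values at $j\pm1$. This is checked separately for equal and for unequal neighboring heights. The same then holds for
\[
\phi(j)=\Ev\bigl[\lambda^{\hat b^+(j)}-\lambda^{\hat b(j)}\bigr].
\]
Let $\check w\le\hat w$ be the deterministic evolution of $2-|j|$ in which every update is downward. Initially $\phi=(\lambda^2-1)\ind_{j=0}$. By induction over the updates, $\phi\le\lambda^2\vartheta^{2-\check w}$. Since $\hat b^+\ge0$ and $\lambda\ge1/\vartheta$,
\[
\Ev\bigl[\vartheta^{-(\hat b^+-\hat w)};\ \hat b^+\ne\hat b\bigr]\le\vartheta^{\check w}\,\frac{\phi}{1-\lambda^{-2}}\le C
\]
at every gap. Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lm:bdry}
Fix polynomially many processes, and a region of size polynomial in $n$. Outside an event of probability $\exp(-n^{1/20})$ the following holds. Let $h,h'$ be vertical translates of two of the processes, which use the same clocks in a parallelogram with sides on the lines $x=i+V^0t$. If $h(\bz)>h'(\bz)$ at an interior point $\bz$, there is an eligible boundary point $\bo$ with $h(\bo)>h'(\bo)$ and
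\[
h(\bz)\le h(\bo)+W'(\bo;\bz)+n^{1/10}.
\]
Here $W'$ uses the clocks of $h'$.
\end{lemma}

\begin{proof}
Start from $b^0=h'$. Go through the boundary points in order of time. Whenever $h(\bo)>b^{i-1}(\bo)$, obtain $b^i$ from $b^{i-1}$ by the operation of Lemma \ref{lm:label}, using the clocks of $h'$. Repeat at the same point if necessary. By monotonicity the last process dominates $h$ in the parallelogram. Take the first $i$ with $b^i(\bz)\ge h(\bz)$. Then $b^i(\bz)\ne b^{i-1}(\bz)$, so the corresponding $\bo$ is eligible. Also $b^i(\bo)<h(\bo)+2$. Lemma \ref{lm:label} gives the inequality.

There are polynomially many parallelograms, operations, and points $\bz$ up to equivalence. Only polynomially many relative translations matter, since we may raise $h'$ as long as $h(\bz)>h'(\bz)$. A union bound completes the proof.
\end{proof}

Note that the error $n^{1/10}$ is incurred once, and not for each operation.

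\begin{proof}[Proof of Proposition \ref{pr:base}]
There are finitely many values of $N$, and the shears are bounded. We let $n_*\to\infty$.

The one-point distributions of $W$ have exponential tails on the scale $t^{1/3}$, uniformly inside the rarefaction fan \cite[Appendix B]{ACG}. For steeper slopes we use $W\le-|x-y|$. Chaining with the triangle inequality makes the lower bounds uniform in the endpoints. Comparison with an earlier starting point and a later endpoint then does the same for the upper bounds. So there is a light $\Xi$ such that, in the frame and for both clock systems,
\be\label{eq:Wb}
W(x,s;y,t)\le\bigl(\Xi+\log^C(2+|y|)\bigr)\delta^{1/4}-3\delta^{-1/3}|x-y|
\ee
whenever $(t-s)\vee n^{-1/2}\le\delta\le1$. Also $W\ge-\Xi$ on the segments in the definition of $X$. With \cite{ACH1,ACH2} these bounds give $W\Rightarrow\cL$ locally uniformly. This yields (H1), where only bounded $R$ need be considered.

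{\sl Proof of {\rm(H2)} and {\rm(H3)}.} The crude bound of Section \ref{sc:hyp} covers $u\ge n^{10}$. So we may assume the event of Lemma \ref{lm:bdry}, and $\Xi\le n^{1/30}$. Each step of a trail has increment at most $W'+n^{1/10}$, in lattice units. Let $\Xi'$ be the largest value along the trail of the bracket in \eqref{eq:Wb}, and put $\delta=(N\Xi')^{-10}$.

A sideways step has length of order $N^{-2/3}$ in the frame. If it lasts less than $\delta$, then by \eqref{eq:Wb} its increment is at most $-3|x-y|-N\Xi'$. There are at most $N+1/\delta$ other steps. Hence $X\le(N\Xi)^C$.

Now assume $\Xi\le N^{1/24}$. Suppose the two clock systems give different values of $W$ for some step. Apply Lemma \ref{lm:bdry} to the two wedge processes, in a parallelogram of half-width $r_n/2$. The point $\bo$ must lie on a side. So by \eqref{eq:Wb} both values are below $-N^{1/12}/C$.

Call such steps, and the short sideways steps, costly. Between costly steps, merge the other steps by the triangle inequality. Their errors add up to $o(1)$. Each merged stretch gains at most $\Xi'$, which is much less than a costly step loses, unless the trail is so long that the previous bound is already negative. So every admissible trail between $\bo=(x,s)$ and $\bz=(y,t)$, with $y$ bounded, has
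\be\label{eq:baseup}
\text{increment}\le\max\bigl\{W(\bo;\bz)+o(1),\ -2|x-y|-N^{1/12}/C\bigr\}.
\ee
Likewise, for bounded $\bo,\bz$, inner members satisfy $h(\bz)-h(\bo)\ge W(\bo;\bz)$ whenever $W(\bo;\bz)>-N^{1/12}/C$. Thus on $\{\Xi\le N^{1/24}\}$ we have $X\le C\Xi$ and $E=o(1)$. Off this event $X\le\Xi^C$ and $E\le2X$. This gives (H2) and (H3), with room to spare, for small $a_0$ and large $u_0$ that do not depend on $N_0$.

{\sl Proof of {\rm(H4)}.} Let $h,h',\bz,\bz'$ satisfy the premise of healing. By \eqref{eq:baseup}, inequality \eqref{eq:ext} is valid here. So for a large fixed $r$, with high probability the trails from $\bz$ and $\bz'$ stay in $(-r,r)$. For small $\delta_0$ it also places $\bz$ and $\bz'$ close to the finite set of midpoints of geodesics from $[-r,r]$ to $[-1,1]$.

Let $\tilde h$ use the basic clocks, and start from $h_0$ on $[-r,r]$, continued by steepest descent. It satisfies the same premise up to $o(1)$. A trail of $(h,\tilde h)$ would end in $(-r,r)$, where there is no damage. So $h=\tilde h$ at $\bz$ and $\bz'$, and similarly for $h'$. The configurations of $\tilde h$ and $\tilde h'$ lie between those of the wedges $W_{\pm r}$ at $\pm r$. It is therefore enough to show that these two wedges have no discrepancy near a midpoint.

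Let $h^-,h^+$ be the ordered stationary pair whose slopes in the frame are $\mp\sigma'$, with $\sigma'$ large. The function $h^+-W_r$ first decreases and then increases. This shape is preserved in time, because discrepancies of opposite signs cannot cross. With high probability it increases between $-3$ and $-2$ at time $1/2$. Then the configuration of $W_r$ is below that of $h^+$ on $[-2,2]$. Symmetrically, that of $W_{-r}$ is above that of $h^-$. So it suffices to consider the discrepancies of $h^\pm$.

By \cite{Ma}, these are the unused services of a discrete queue, in which a service is unused with probability at most $(q/p)^k$ when $k$ customers are present. The rescaled queue converges to a reflected Brownian motion, and the number of unused services to its local time. Hence the discrepancies accumulate only on the support of $d(\fh^+-\fh^-)$. Here $\fh^\pm$ are the limiting profiles, which are given by the variational formula with $\cL$ \cite{ACH2}.

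By (F3)(a,c), the maximizing geodesics for $\fh^+$ and $\fh^-$ from all points near a midpoint pass through a common point. So $\fh^+-\fh^-$ is constant near each midpoint. Choose $r$, then $\sigma'$, then $\delta_0$, then $N_0$. The probability of failure is then below $q_0/2$.

{\sl Small $\e$.} Now fix $n_*$. For $u\ge n^{10}$ the bounds in (H2) and (H3) hold for all rates. Up to an arbitrarily small error, uniform over families, the remaining events depend on the rings in a fixed box. The probability that one of these rings has its mark within $\e$ of an ASEP threshold tends to 0 with $\e$. If none does, the perturbed process and ASEP make the same moves. So the hypotheses persist for small $\e$.
\end{proof}

\section{Proof of the theorems}\label{sc:end}

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $n_*$ and $\e$ as in Proposition \ref{pr:base}. By Proposition \ref{pr:step}, (H1)--(H4) hold at all larger scales. By (H1), $\pi_n$ converges to some $\pi=(H,V,\alpha,\beta)$, and $|\pi_n-\pi|_n\le C\eta_n$.

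The proof of Lemma \ref{lm:conv} applies to this fixed process as $n\to\infty$. Condition on the initial states and take them as members of the family. The lower bound of the lemma gives
\[
\liminf\fh^n_t(y)\ge\sup_x\{f(x)+\cL(x,0;y,t)\}.
\]
For the upper bound, follow the trail of $(h,h-2)$ from $(y,t)$ back to time 0. By \eqref{eq:far} with large $M$, and the linear growth condition, its starting point stays bounded. The trail bound of the lemma then gives the reverse inequality. Both bounds are locally uniform, and use the same $\cL$ for all members. For a general $T$, use the scale $n\in[T,2T)$ and the scale invariance of $\cL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cor}]
In (a) the initial height is the wedge, so the limit is $\cL(0,0;0,1)$.

In (b), $\fh^t_0$ converges to a multiple of Brownian motion. By the definition of $X$,
\[
-CX\le\fh^t_1(0)\le CX+\sup_x\{\fh_0^t(x)-|x|\}.
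\]
By (H2), $|\fh^t_1(0)|$ is light. So its variance converges to that of the limit, which is not degenerate by Lemma \ref{lm:dens}.

In (c), normalize the two heights to agree left of the origin, so that the initial damage is the right half-line. Suppose the leftmost discrepancy at time $t$ has rescaled position $y<0$. It is damaged, so a trail joins it to some $x\ge0$ at time 0. Compare the bound on this trail with the lower bound along the vertical segment at $y$. This gives
\[
|y|+x\le CX(y)+\fh_0^t(x)-\fh^t_0(y)+o(1),
\]
where $X(y)$ belongs to the frame centered at the integer nearest $y$. By (H2) and the sublinear growth of $\fh_0^t$, the variable $|y|$ is light. The rightmost discrepancy is treated in the same way. This proves the upper bound.

With positive probability, all maximizers of $f(x)+\cL(x,0;1,1)$ lie in $x<-1$. A trail from $(1,1)$ would have to start near a maximizer, where there is no damage. So with probability bounded away from zero, the two heights agree at rescaled position 1. They differ far to the right. Hence $\Delta(t)\ge\alpha t^{2/3}$ on that event, which proves the lower bound.
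\end{proof}

\end{document}
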